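\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem*{cor*}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\hgt}{\operatorname{ht}}

\title{Subconvexity for Symmetric Squares of Prime Level\\ and Non-Real Nebentypus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a holomorphic newform of fixed weight and prime level $p$, whose nebentypus is not real. We show that
$$L\left(\tfrac12+it,\sym^2f\right)\ll p^{1/2-\delta}(1+|t|)^A$$
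with an absolute $\delta>0$. The conductor is $p^2$, so this breaks convexity in the level aspect, including at the central point.
\end{abstract}

\section{Introduction}

Let $f$ be a holomorphic newform of weight $k\geq1$, prime level $p$ and nebentypus $\chi$, where $\chi^2\neq1$. Write $\lambda_f(n)$ for its normalised Hecke eigenvalues. For $\Re s>1$ its symmetric square $L$-function is
$$L(s,\sym^2f)=L(2s,\chi^2)\sum_{n\geq1}\frac{\lambda_f(n^2)}{n^s}.$$
This is an Euler product of degree three, with factor $(1-\lambda_f(p)^2p^{-s})^{-1}$ at $p$. By Gelbart and Jacquet \cite{GJ} it belongs to an automorphic representation of $GL(3)$. It is entire, and its functional equation has conductor $p^2$. For fixed $t$ the convexity bound is therefore
$$L\left(\tfrac12+it,\sym^2f\right)\ll p^{1/2+\epsilon},$$
and the Lindel\"of hypothesis would give $p^\epsilon$. Our main result lowers the exponent $1/2$.

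\begin{thm}\label{main}
There is an absolute constant $\delta>0$ such that, for all $f$ as above and all real $t$,
$$L\left(\tfrac12+it,\sym^2f\right)\ll_k p^{1/2-\delta}(1+|t|)^{A},\qquad A=A(k).$$
\end{thm}

\begin{cor*}
There is $\delta'=\delta'(k)>0$ such that $\sum_{n\leq N}\lambda_f(n^2)\ll_k N^{1-\delta'}$ for all $N\geq p^{1-\delta'}$.
\end{cor*}

Theorem \ref{main} covers all but two of the characters modulo $p$. It does not cover the trivial or the quadratic character. The value of $\delta$ is very small, and the dependence on $t$ is only polynomial. The theorem follows from a statement on $GL(3)$ which assumes neither self-duality nor the Ramanujan conjecture at the unramified primes.

\begin{thm}\label{gl3}
Fix a tempered representation $\pi_\infty$ of $GL_3(\R)$. Let $\pi$ be a cuspidal representation of $GL_3(\A_\Q)$ with archimedean component $\pi_\infty$ and central character of finite order, unramified at all primes $q\neq p$. Suppose that $\pi_p=\Ind(\mu_1,\mu_2,\mu_3)$ with unitary $\mu_i$, where $\mu_2$ is unramified and $\mu_1,\mu_3,\mu_1/\mu_3$ have conductor $p$. Let $\vartheta$ be the Hecke character of finite order and conductor $p$ for which $\mu_1\vartheta_p$ is unramified. Then for $T\geq2$ and $|t_1|,|t_2|,|t_3|\leq T$,
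$$L(\tfrac12+it_1,\pi)\,L(\tfrac12+it_2,\pi\otimes\vartheta)\,L(\tfrac12+it_3,\pi)\ll_{\pi_\infty}p^{3/2-3\delta}T^{A}.$$
Here $\delta>0$ is absolute and $A$ depends only on $\pi_\infty$.
\end{thm}

For trivial nebentypus, Iwaniec and Michel \cite{IM} proved a second moment bound which just recovers $p^{1/2+\epsilon}$. Dasaratharaman and Munshi \cite{DM}, whose paper was our starting point, gave the bound $p^{1/2+\epsilon}t^{2/3+\epsilon}$. This saves in $t$ but not in $p$. An earlier preprint of Munshi \cite{Mu17} claims a power saving in $p$ for trivial nebentypus. To our knowledge it has not been published, and our case is disjoint from it. For the forms in Theorem \ref{main} we know of no earlier saving in $p$ beyond the logarithmic ones that hold for general $L$-functions \cite{So,ST}.

Subconvexity in degree three is much better understood in other aspects. The $t$-aspect was opened by Xiaoqing Li \cite{Li11} and Munshi \cite{Mu15}. Khan and Young \cite{KY} obtained hybrid bounds for symmetric squares of level one, and Nelson \cite{Ne} treated all degrees under uniform growth of the archimedean parameters. In the level aspect, the closest result is due to Mitra \cite{Mi}. He proves subconvexity for the symmetric squares of a class of forms of level $p^2$, chosen so that the conductor is $p^3$ and does not drop. In Theorem \ref{main} one of the three local characters is unramified, and the conductor does drop.

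We follow the strategy of Michel and Venkatesh \cite{MV}, and bound a Rankin--Selberg period by the Cauchy--Schwarz inequality and an amplifier in the style of Duke, Friedlander and Iwaniec \cite{DFI}. We do this on $GL(3)\times GL(3)$, with Eisenstein wave packets as in \cite{Ne}. The new ingredients are the choice of the Eisenstein series and the non-concentration estimate of Lemma \ref{flat}.

\section{Tools and Outline}

We keep the hypotheses of Theorem \ref{gl3}. By the convexity bound we may assume that $p$ is large and $T\leq p^{1/100}$. The letters $C$ and $\kappa$ denote large and small positive absolute constants, which may change from line to line. Implied constants may depend on $\pi_\infty$ and $\epsilon$.

Let $G=GL_3$, with upper triangular Borel subgroup $B$, unipotent radical $N$, and mirabolic subgroup $P$. Vectors are rows, so $P$ is the stabiliser of $e_3$. Let $\psi$ be the standard character of $\A/\Q$, and let $K_q=G(\Z_q)$. Put
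$$K'=\{k\in K_p:k_{31}\equiv k_{32}\equiv0\},\qquad K''=\{k\in K_p:k_{21}\equiv k_{31}\equiv0\},\qquad I=K'\cap K'',$$
with congruences modulo $p$. We give
$$X=G(\Q)\R_{>0}\backslash G(\A)\cong G(\Q)\backslash G(\A)^1$$
its invariant probability measure. Each point has a representative $g=g_\infty k$ with $g_\infty\in SL_3(\R)$ and $k\in\prod_qK_q$. It determines the unimodular lattice $\Lambda(g)=\Z^3g_\infty$.

The period depends on the following \emph{archimedean data}:
\begin{itemize}
\item a smooth vector $W_\infty$ in the $\psi$-Whittaker model of $\pi_\infty$;
\item functions $u\in C_c^\infty(\R^3\setminus0)$ and $h\in C_c^\infty(SL_3(\R))$, with $h$ supported in a fixed compact neighbourhood of $1$;
\item a function $b\in C_c^\infty(\R_{>0}N(\R)\backslash G(\R))$ with $b(mg)=\vartheta_\infty(m_{22})b(g)$ for diagonal sign matrices $m$.
\end{itemize}
On $SL_3(\R)$ we view $b$ as a function of the orthogonal pair $(\eta,\zeta)=(e_2g\times e_3g,\,e_3g)$. Let $\Delta\geq T$, and fix a large absolute integer $d$. The data have \emph{size} $\Delta$ if two conditions hold. First, the $d$-th Sobolev norm of $W_\infty$ and the $C^d$ norms of $u,h,b$ are at most $\Delta$. Second, all vectors in the supports of $u$ and $b$ have length in $[\Delta^{-1},\Delta]$.

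\medskip\noindent\textit{The cusp form.} Let $\varphi\in\pi$ have Whittaker function $W_\infty W_p\prod_{q\neq p}W_q$. Here $W_q$ is the normalised spherical vector. The vector $W_p$ transforms under $I$ by $\mu_1(k_{11})\mu_3(k_{33})$ and has $W_p(1)=1$. It is constructed in Section \ref{atp}.

\medskip\noindent\textit{The theta series.} For $g\in G(\A)^1$ let $\Theta(g)=\sum_{\xi\in\Q^3}\Phi(\xi g)$, where
$$\Phi_\infty(x)=u(x/p^{2/3}),\qquad \Phi_p(x)=\bar\mu_3(x_3)1_{p\Z_p\times p\Z_p\times\Z_p^\times}(x),\qquad\Phi_q=1_{\Z_q^3}.$$
It transforms by a character under $K'$.

\medskip\noindent\textit{The Eisenstein series.} Fix a sufficiently small absolute $\kappa_0>0$, and put
$$J=p^{\kappa_0},\qquad R=J^{1/3},\qquad M=(p/J)^{1/2},\qquad a_0=\diag\big(R^{-1},\sqrt{R/p},\sqrt{pR}\big).$$
For $z\in\mathbb{C}^3$ with $z_1+z_2+z_3=0$, define a section $f_z$ of $\Ind(|\cdot|^{z_1},\vartheta|\cdot|^{z_2},|\cdot|^{z_3})$ as follows. At $q\neq p$ it equals $1$ on $K_q$. At infinity it is $a_0^{-z}b_z$, where
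$$b_z(g)=\int b(ag)\,a^{-z}\,(a_3/a_1)\,da,$$
and $a$ runs over positive diagonal matrices of determinant one. On $K_p$ it is
$$f_p(k)=\sqrt p\;\omega(k_{21})\,1_{k_{31}\equiv0}.$$
Here $\omega$ is the non-trivial character of $\F_p^\times$ given by $\vartheta_p$, and $\omega(0)=0$. Let $F_0$ be the pseudo-Eisenstein series
$$F_0(g)=\sum_{\gamma\in B(\Q)\backslash G(\Q)}\int f_z(\gamma g)\,dz,$$
with $dz$ dual to $da$. It is bounded, has compact support, and transforms by a character under $K''$.

Let $\mathcal Q$ be the set of primes in $[M,M+M/(10T)]$. Then $|\mathcal Q|\gg M/(T\log M)$, by the prime number theorem in short intervals. Let $\mathcal T$ be the average over $q\in\mathcal Q$ of the Hecke operators $q^{-1}[K_q\diag(1,1,q^{-1})K_q]$, whose Satake transform is $\sum_i\alpha_i^{-1}$. Let $\mathcal R$ be the Hecke operator at $2$ with Satake transform $\prod_{i\neq j}(\alpha_i/\alpha_j-2)$. Let $\mathcal D$ be the composite of $\mathcal T$, $\mathcal R$ and right convolution by $h$, and put $F=\mathcal DF_0$.

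\begin{thm}\label{period}
For data of size $\Delta$,
$$\mathcal I:=\int_X\varphi F\Theta\ll\Delta^Cp^{-\kappa}.$$
\end{thm}

\subsection{Outline}

Ignore $\Delta$ and $p^\epsilon$. The three functions $\varphi,F,\Theta$ have $L^2$-norm about one, and $\mathcal I$ is roughly $p^{-3/2}$ times the product in Theorem \ref{gl3}. So any power saving in $\mathcal I$ gives subconvexity.

The Cauchy--Schwarz inequality removes $\varphi$ and leaves Hecke translates of $\int|F|^2|\Theta|^2$. On an orbit of $K_p$, the function $|\Theta|^2$ lives on the points of $\mathbb P^2(\F_p)$, and $|F|^2$ lives on the lines. The integral runs over incident pairs. The incidence graph has normalised second eigenvalue below $p^{-1/2}$. Hence the two factors decouple, unless much of the mass of $F$ lies where $|F|$ is as large as $\sqrt p$. The trivial bound for $F$ is exactly $\sqrt p$, so we must save a little more.

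This is why we write $F=\mathcal DF_0$. The function $F_0$ is a normalised sum of only $J$ terms. Gowers norms and Weil's bound show that it is rarely near its trivial bound $\sqrt J$. The operator $\mathcal D$ costs $M=\sqrt{p/J}$ in $L^\infty$ and essentially nothing in $L^2$. So $F$ is rarely near $\sqrt p$.

\subsection{Lattices and Incidences}

For a unimodular lattice $\Lambda\subset\R^3$, let $\lambda_1(\Lambda)$ be its first minimum, and put
$$\hgt\Lambda=\max\big(\lambda_1(\Lambda)^{-1},\lambda_1(\Lambda^*)^{-1}\big).$$
We use three standard facts from reduction theory.
\begin{itemize}
\item For $r\geq1$, both $\Lambda$ and $\Lambda^*$ have $O(r^3\hgt\Lambda)$ vectors of length at most $r$.
\item The set $\{\hgt\Lambda>Y\}$ has measure $O(Y^{-3})$.
\item A planar lattice of covolume $D$ has $O(1+r^2/D)$ primitive vectors of length at most $r$.
\end{itemize}
Write $\mathcal P$ for the average over right translation by $K_p$.

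\begin{lem}\label{inc}
If $\alpha\in L^2(X)$ is $K''$-invariant and $\beta\in L^2(X)$ is $K'$-invariant, then
$$\Big|\int_X\alpha\,(\beta-\mathcal P\beta)\Big|\leq p^{-1/2}\|\alpha\|_2\|\beta\|_2.$$
\end{lem}

\begin{proof}
The sets $K_p/K'$, $K_p/K''$ and $K_p/I$ are the points, lines and flags of $\mathbb P^2(\F_p)$. The incidence matrix times its transpose is $p$ times the identity plus the all-ones matrix. So its singular values are $p+1$, on the constants, and $\sqrt p$. Apply this on each $K_p$-orbit, and use Cauchy--Schwarz over the orbits.
\end{proof}

\subsection{Rankin--Selberg Bounds}

\begin{lem}[Xiannan Li]\label{li}
If $\sigma$ is a unitary cuspidal representation of $GL_n(\A_\Q)$, $n\leq3$, with analytic conductor $C(\sigma)$, then $L(1+\epsilon,\sigma\times\tilde\sigma)\ll C(\sigma)^\epsilon$.
\end{lem}

See \cite{Li10}. This implies the convexity bound for $L(s,\sigma)$. It also implies $\sum_{q\leq x}|\lambda_\sigma(q)|^2\ll C(\sigma)^\epsilon x^{1+\epsilon}$, where $q$ runs over unramified primes.

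\subsection{Gowers Norms}

We use the generalised von Neumann inequality \cite[\S1.3]{Tao}. Let $l_1,\dots,l_j$, with $j\leq8$, be affine forms on $\F_p^2$ whose linear parts are non-zero and pairwise non-proportional. Then
\begin{equation}\label{vN}
\Big|\E_{x\in\F_p^2}\prod_iE_i(l_i(x))\Big|\leq\|E_1\|_{U^7}\prod_{i>1}\|E_i\|_\infty .
\end{equation}
The next proof follows Burgess \cite{Bu}: short shifts, a high moment, and Weil's bound.

\begin{lem}\label{gowers}
Let $V$ be supported in $[-\Delta,\Delta]^2$, with supremum and Lipschitz constant at most $\Delta$. For $t\in\F_p$ put
$$E(t)=\sum_{\substack{\gcd(c,d)=1\\ c+dt\equiv0\ (p)}}\bar\omega(d)\,V\Big(\frac c{\sqrt p},\frac d{\sqrt p}\Big).$$
Then $\|E\|_{U^7}\ll\Delta^Cp^{-\kappa}$.
\end{lem}

\begin{proof}
Let $H=\lfloor p^{1/200}\rfloor$. Since $E\ll\Delta^3$, we may assume $\Delta\leq H^{1/10}$. With $\mathcal C$ denoting complex conjugation, put
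$$\Box(\phi)=\E_{h^0,h^1\in\{1,\dots,H\}^7}\prod_{\varepsilon\in\{0,1\}^7}\mathcal C^{|\varepsilon|}\phi(h_1^{\varepsilon_1}+\dots+h_7^{\varepsilon_7})\ \geq0.$$
Apply $|\E_t\phi(t)|^2\leq\E_t|\E_{h\leq H}\phi(t+h)|^2$ in each of the seven directions. This gives
$$\|E\|_{U^7}^{128}\leq\E_t\,\Box(E(t+\cdot)).$$

Let $\Gamma_t=\{(c,d)\in\Z^2:c+dt\equiv0\}$ and $(c,d)n_h=(c-hd,d)$, so that $\Gamma_{t+h}=\Gamma_tn_h$. For $0\leq h\leq7H$, call $v\in\Gamma_t$ \emph{active at} $h$ if $vn_h/\sqrt p\in[-2\Delta,2\Delta]^2$. Only $O(\Delta^2)$ primitive vectors are active at a given $h$.

Discard those $t$ for which some non-zero active vector has $|d|\leq H^{-2/3}\sqrt p$. Such a vector has $d\neq0$ and $c\ll H^{1/3}\sqrt p$, and it determines $t$. So we discard $O(pH^{-1/3})$ values. For the remaining $t$ we have the following.
\begin{itemize}
\item Each non-zero vector is active only on an interval of length at most $4\Delta H^{2/3}$.
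\item We have $\lambda_1(\Gamma_t)\geq H^{-2/3}\sqrt p$. Hence a reduced basis $v_i=(c_i,d_i)$ has lengths at most $H\sqrt p$, and every active vector is $mv_1+nv_2$ with $|m|,|n|\leq H^2$.
\item An active vector is primitive in $\Z^2$ exactly when $\gcd(m,n)=1$.
\end{itemize}

Let $g_t$ be the matrix with rows $v_i/\sqrt p$. Divide the remaining $t$ into $O(H^{28})$ classes on which the entries of $g_t$ vary by at most $H^{-6}$. If $t$ lies in the class of $t_0$, then for $0\le h\le 7H$
$$E(t+h)=\phi_{\mathbf d}(h)+O(\Delta^3H^{-3}),\qquad \phi_{\mathbf d}(h)=\sum_{\gcd(m,n)=1}\bar\omega(md_1+nd_2)V\big((m,n)g_{t_0}n_h\big),$$
where $\mathbf d=(d_1,d_2)$ comes from $t$. Within a class, $\Box(\phi_{\mathbf d})$ depends only on the image of $\mathbf d$ in $\mathbb P^1(\F_p)$. The vector $\mathbf d$ is primitive, and $\sqrt p/H\ll|\mathbf d|\ll H\sqrt p$. So each image arises from $O(H^2)$ vectors $\mathbf d$. Each of these arises from $O(H^2)$ values of $t$, because $c_1d_2-c_2d_1=\pm p$. Therefore
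\begin{equation}\label{complete}
\frac1p\sum_{t\text{ not discarded}}\Box(\phi_{\mathbf d})^{600}\ll H^{32}\max_{t_0}\E_{\mathbf d\in\mathbb P^1(\F_p)}\Box(\phi_{\mathbf d})^{600}.
\end{equation}

Expand the last power. We get $600$ cubes, and at each vertex a primitive vector of $\Gamma_{t_0}$ that is active there. Distinct pairs $\pm(m,n)$ are non-proportional modulo $p$. So if some pair occurs exactly once, Weil's bound shows that the average over $\mathbf d$ is $O(p^{-1/2})$.

Otherwise the vertex $\varepsilon=0$ of each cube is within $4\Delta H^{2/3}$ of some other vertex. This gives $600$ linear forms in the shifts that are all small. Every cube is involved in one of them, and each involves at most two cubes. So at least $300$ of the forms are independent, and the proportion of such shifts is $O((\Delta H^{-1/3})^{300})$.

Thus \eqref{complete} is $O(\Delta^CH^{32-100})$, and H\"older's inequality finishes the proof.
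\end{proof}

\subsection{Archimedean Integrals}

Write $\bs=(s_1,s_2,s_3)$ with $s_i=s+z_i$. Let $W_z$ be the Jacquet integral, for $\bar\psi$, of the right convolution of $b_z$ by $h$. Put
$$Z(\bs)=\int_{N(\R)\backslash G(\R)}W_\infty(g)W_z(g)u(e_3g)|\det g|^s\,dg .$$

\begin{lem}\label{arch}
(1) The function $Z$ continues holomorphically to $\Re s_i>0$ and decays rapidly in vertical strips. For $1/10\leq\Re s_i\leq1$ we have $Z(\bs)\ll\Delta^C(1+|\bs|)^{-100}$.

(2) There are data of size $T^{A}$, with $A=A(\pi_\infty)$, such that $|Z(\frac12+it_1,\frac12+it_2,\frac12+it_3)|\geq1$.
\end{lem}

\begin{proof}
(1) The Jacquet functional on a flat section $v$ is entire in $z$. For bounded $\Re z$ it is $O((1+|z|)^D\|v\|_{C^D})$ for some $D$; see \cite{J04}, \cite[\S14]{vdB} or \cite[\S9]{Ne}. So for large $\Re s$ the zeta integral is bounded by a polynomial in $z$ times fixed smooth norms of $W_\infty$, $v$ and $u$.

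The integral is a holomorphic multiple of the local $L$-factor, of moderate growth in vertical strips, and it satisfies the local functional equation \cite[\S2]{J09}. Since $\pi_\infty$ is tempered, that $L$-factor has no poles with all $\Re s_i>0$. Stirling's formula and the Phragm\'en--Lindel\"of principle extend the bound to $\Re s_i\geq1/10$, with a polynomial factor in $\bs$. The same works in any closed strip with $\Re s_i>0$. Finally, $b_z$ decays rapidly in $z$, and replacing $u$ by $(x\cdot\nabla)u$ multiplies $Z$ by $-3s$. This gives the decay.

(2) Let $(s,z)$ be the given point. Choose a section $v$ at $z$, supported on the open Bruhat cell, whose Whittaker function satisfies $W_v(1)=1$. Its smooth norms can be taken polynomial in $T$.

The Kirillov model of $\pi_\infty$ contains $C_c^\infty(N\backslash P,\psi)$ \cite{Ke}, and the inclusion is continuous by the closed graph theorem. Take $W_\infty|_P$ to be an approximate identity whose radius is a large negative power of $T$. Then the Sobolev norms of $W_\infty$ are polynomial in $T$, and
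$$\int_{N\backslash P}W_\infty W_v|\det|^{s-1}$$
is close to $1$.

By $G(\R)$-equivariance, derivatives of $u$ can be moved to $W_\infty$ and $v$. So by the bound in (1) and Sobolev's lemma, the zeta integral is given near $e_3$ by integrating $u$ against a function whose gradient is polynomial in $T$. Up to a normalising constant, the value of this function at $e_3$ is the displayed integral. This is clear for large $\Re s$ and follows in general by continuation.

Take $u$ and $h$ to be approximate identities at $e_3$ and $1$, again of polynomially small radius. Take $b$ to be $v$ times a fixed bump function of mass one in the diagonal Iwasawa coordinate, so that $b_z=v$. After scaling $u$ by a constant we have $|Z|\geq1$.
\end{proof}

\section{Application of the Rankin--Selberg Method}

\subsection{The Integral at $p$}\label{atp}

Let $\mu,\nu,\lambda$ be characters of $\Q_p^\times$ of conductor $p$, $1$ and at most $p$ respectively. Let $\sigma=\Ind(\mu,\nu)$. Let $v\in\sigma$ transform by $\mu(k_{11})$ under the Iwahori subgroup $I_2$ of $GL_2$. Write $a(y)=\diag(y,1)$, and let $w_2$ be the transposition matrix. A Gauss sum computation gives the familiar values of the normalised Whittaker function of $v$:
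\begin{equation}\label{gl2}
W'(a(y))=\mu(y)|y|^{1/2}1_{|y|\leq1},\qquad W'(a(y)w_2)=\varepsilon\,\mu(p)^{-1}\nu(py)|py|^{1/2}1_{|y|\leq p}.
\end{equation}
Here $\varepsilon$ is a normalised Gauss sum, which depends only on $\mu|_{\Z_p^\times}$ and $\psi$.

Let $Q$ be the standard parabolic subgroup of type $(1,2)$. Let $w$ be the matrix with rows $e_3,e_1,e_2$. For a column $x\in\Q_p^2$, let $n(x)$ be the identity matrix with last column changed to $(x_1,x_2,1)^T$. The Jacquet integral of a $\sigma$-valued section $f$ of $\Ind_Q^G(\lambda\otimes\sigma)$ satisfies
\begin{equation}\label{jac}
W_f(\diag(m,1))=|\det m|^{1/2}\int_{\Q_p^2}W'_{f(wn(x))}(m)\,\bar\psi(e_2mx)\,dx\qquad(m\in GL_2(\Q_p)).
\end{equation}
Take $f$ supported on $QwI$ with $f(w)=v$, transforming under $I$ by $\mu(k_{11})\lambda(k_{33})$. We obtain a Whittaker function $W_{\mu,\nu}$ with
$$W_{\mu,\nu}(\diag(m,1))=|\det m|^{1/2}\,1_{\Z_p^2}(e_2m)\,W'(m).$$
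We take $W_p=W_{\mu_1,\mu_2}$, with $\lambda=\mu_3$.

Let $W_{\mu',\nu'}$ be a second such function, formed with $\bar\psi$, and suppose $\mu\mu'$ is unramified. The two Gauss sums in \eqref{gl2} are then conjugate. Put $\alpha=\mu\mu'(p)p^{-s}$ and $\beta=\nu\nu'(p)p^{-s}$. In the next integral, sum over the centre and over the cells $I_2$ and $I_2w_2I_2$, which have volumes $1/(p+1)$ and $p/(p+1)$. This gives
\begin{equation}\label{pair}
\begin{aligned}
\int_{N\backslash P}W_{\mu,\nu}W_{\mu',\nu'}|\det|^{s-1}&=\frac1{(p+1)(1-\alpha\beta)}\Big(\frac1{1-\alpha}+\frac1{\alpha(1-\beta)}\Big)\\
&=\frac1{(p+1)\,\alpha(1-\alpha)(1-\beta)}.
\end{aligned}
\end{equation}
In particular the squared Kirillov norm $\int_{N\backslash P}|W_p|^2$ is $\asymp1$.

Now consider $f_p$. Put $\nu_i=|\cdot|^{z_i}$ and $\mu'=\vartheta_p|\cdot|^{z_2}$. View $f_p$ in $\Ind_Q^G(\nu_1\otimes\sigma)$ with $\sigma=\Ind(\mu',\nu_3)$. Normalise $v\in\sigma$ by $v(1)=1$. Its Jacquet integral is
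$$W'_v(1)=\int_{|x|>1}\vartheta_p(-1/x)|x|^{z_3-z_2-1}\psi(x)\,dx=\varepsilon'p^{z_3-z_2-1/2},\qquad|\varepsilon'|=1 .$$
The Iwasawa decomposition gives
$$p^{-1/2}f_p(wn(x))=\begin{cases}v&x\in\Z_p^2,\\ |r|^{-z_1-3/2}\,\sigma\!\left(\begin{smallmatrix}1&ar\\0&r\end{smallmatrix}\right)v&x=(ar,r)^T,\ a\in\Z_p,\ |r|>1,\\ 0&\text{otherwise.}\end{cases}$$
Insert this in \eqref{jac}, with $\psi$ and $\bar\psi$ exchanged. For $y=p^j$, $j\geq0$, and $\alpha_i=p^{-z_i}$ we get
\begin{align*}
W_{f_p}(\diag(y,y,1))&=\varepsilon'p^{z_3-z_2}|y|\,\mu'\nu_3(y)\Big(1+\int_{|r|>1}|r|^{z_3-z_1-1}\psi(yr)\,dr\Big)\\
&=c(z)\,|y|\,\mu'(y)\,\frac{\alpha_1^{j+1}-\alpha_3^{j+1}}{\alpha_1-\alpha_3},
\end{align*}
where $c(z)=\varepsilon'p^{z_3-z_2}(1-p^{z_3-z_1-1})$.

For generic $z$, the vectors with the same $I$-character as $f_p$ form a space of dimension two. It is spanned by $W_{\mu',\nu_1}$ and $W_{\mu',\nu_3}$, whose values at $\diag(y,y,1)$ are $|y|\mu'(y)\alpha_i^j$. Hence
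$$W_{f_p}=c(z)\,\frac{\alpha_1W_{\mu',\nu_1}-\alpha_3W_{\mu',\nu_3}}{\alpha_1-\alpha_3}.$$
The function $W_p(g)W_{f_p}(g)\Phi_p(e_3g)$ is right $I$-invariant and is supported on $PK'=PI$. The group $K'$ has volume $1/(p^2+p+1)$. So \eqref{pair} yields
\begin{equation}\label{local}
\int_{N\backslash G}W_pW_{f_p}\Phi_p(e_3g)|\det g|^s\,dg=c_p\,p^{s+z_3-3}\,\frac{L_p(s_1,\pi)L_p(s_2,\pi\otimes\vartheta)L_p(s_3,\pi)}{\zeta_p(1+z_1-z_3)},
\end{equation}
where $c_p$ is independent of $\bs$ and $|c_p|\asymp1$.

\subsection{Unfolding}

By Mellin inversion, $\Theta$ is an integral of mirabolic Eisenstein series in $s$, and $F$ is an integral of Borel Eisenstein series in $z$. Take $\Re(z_1-z_2)$ and $\Re(z_2-z_3)$ large, and then $\Re s$ large. Unfold as in \cite{JS}. Use the Casselman--Shalika formula at $q\neq p$ and \eqref{local} at $p$.

The dilation in $\Phi_\infty$ contributes $p^{2s}$, and $a_0^{-z}=M^{-z_1}p^{-z_3}$. So the total power of $p$ is $p^{3s-3}$, and
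\begin{equation}\label{unfold}
\mathcal I=c\int\mathcal G(\bs)\,d\bs,\qquad \mathcal G(\bs)=\frac{m(z)\,\Pi(z)\,Z(\bs)\,\mathcal L(\bs)}{D(z)},
\end{equation}
with $|c|\asymp1$. Here $\Pi(z)$ is the eigenvalue of $\mathcal R$, and
\begin{align*}
\mathcal L(\bs)&=p^{s_1+s_2+s_3-3}L(s_1,\pi)L(s_2,\pi\otimes\vartheta)L(s_3,\pi),\\
D(z)&=L(1+z_1-z_2,\bar\vartheta)\,L(1+z_2-z_3,\vartheta)\,\zeta(1+z_1-z_3),\\
m(z)&=M^{-z_1}\,\E_{q\in\mathcal Q}\big(q^{z_1}+\bar\vartheta(q)q^{z_2}+q^{z_3}\big).
\end{align*}
By Lemma \ref{arch}, the contour may be moved anywhere in the region $\Re s_1>\Re s_2>\Re s_3>0$. Both $\pi$ and $\pi\otimes\vartheta$ have conductor $p^2$, so convexity gives
\begin{equation}\label{convex}
\mathcal L(\bs)\ll p^\epsilon(1+|\bs|)^5\qquad(0\leq\Re s_i\leq1).
\end{equation}

\section{The Three Factors}

\subsection{The Cusp Form}

Let $\gamma_0=\diag(p^{-1},p^{-1},1)\in G(\Q_p)$. Put
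$$\Lambda'(g)=\Lambda(g\gamma_0),\qquad\mathfrak h(g)=\max(\hgt\Lambda(g),\hgt\Lambda'(g)).$$
The lattice $\Lambda'(g)$ is invariant under $K'$. The vectors $\xi g_\infty/p^{2/3}$ that occur in $\Theta(g)$ lie in $\Lambda'(g)$. Hence $\Theta\ll\Delta^C\mathfrak h$.

\begin{lem}\label{cusp}
We have $\int_X|\varphi|^2\mathfrak h^3\ll\Delta^Cp^\epsilon$.
\end{lem}

\begin{proof}
Let $\varphi'$ be $\varphi$, or its right translate by $\gamma_0^{-1}$, or the image of one of these under $g\mapsto g^{-T}$. It suffices to bound $\int|\varphi'|^2\lambda_1(\Lambda(g))^{-3}$.

We have $\lambda_1(\Lambda)^{-3}\ll\sum_{0\neq\xi\in\Lambda}|\xi|^{-3-3\epsilon}$. The right side is the unramified mirabolic Eisenstein series at $1+\epsilon$. Unfolding bounds the integral by
$$\Delta^CL(1+\epsilon,\pi\times\tilde\pi)\int_{N\backslash G(\Q_p)}|W_p'(g)|^2\,1_{\Z_p^3}(e_3g)\,|\det g|^{1+\epsilon}\,dg,$$
where $W'_p$ is the local component of $\varphi'$. This vector is fixed by the principal congruence subgroup of level $p^2$, so $|\det g|\leq p^6$ on the support of the integrand.

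With exponent $1$ in place of $1+\epsilon$, the local integral is a bounded multiple of the squared Kirillov norm of $W'_p$. That norm is invariant under translation \cite{Be} and under passing to the contragredient. So it is $O(1)$ by \eqref{pair}. Now apply Lemma \ref{li}.
\end{proof}

\subsection{The Eisenstein Series}

\begin{lem}\label{flat}
The function $F$ lies in the unitary Borel Eisenstein spectrum, and $\|F\|_2\ll\Delta^C$. Moreover $F=F^\flat+F^\sharp$, where both parts transform under $K''$ as $F$ does, and
$$\|F^\flat\|_\infty\ll\Delta^Cp^{1/2-\kappa},\qquad\|F^\sharp\|_2\ll\Delta^Cp^{-\kappa}.$$
\end{lem}

\begin{proof}
\textit{Step 1: the lattice sum.} Let $g=g_\infty k$ and $\Lambda=\Lambda(g)$. Define $\ell:\Lambda\to\F_p$ by $\ell(\xi g_\infty)=(\xi k_p)_1\bmod p$. For fixed $\Lambda$, the form $\ell$ is uniformly distributed among non-zero linear forms. Since $B(\Q)\backslash G(\Q)=B(\Z)\backslash G(\Z)$, the definition of $F_0$ reads
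$$F_0(g)=\frac1{2\sqrt J}\sum_{\eta\in\mathcal N}E_\eta(\ell),\qquad E_\eta(\ell)=\sum_{\substack{\zeta\in\Lambda\cap\eta^\perp\text{ primitive}\\ \ell(\zeta)=0}}\omega(\ell(\zeta'))\,b\Big(\frac\eta R,\frac\zeta{\sqrt{pR}}\Big).$$
Here $\zeta'\in\Lambda$ satisfies $\zeta'\times\zeta=\eta$. The set $\mathcal N$ consists of the primitive $\eta\in\Lambda^*$, up to sign, with $R/\Delta\leq|\eta|\leq\Delta R$. Thus $|\mathcal N|\ll\Delta^3J\hgt\Lambda$.

If $\ell$ vanishes on $\Lambda\cap\eta^\perp$, then $E_\eta=0$. Otherwise $\zeta$ is a primitive vector of a planar lattice of covolume $p|\eta|$. So $E_\eta\ll\Delta^C$ in all cases. It follows that
\begin{equation}\label{high}
\int_{\hgt\Lambda>J^4}|F_0|^2\ll\Delta^CJ\int_{\hgt\Lambda>J^4}(\hgt\Lambda)^2\ll\Delta^CJ^{-3}.
\end{equation}

\textit{Step 2: correlations.} Fix $\Lambda$ with $\hgt\Lambda\leq J^4$. Let $r\leq4$, and let $\eta_1,\dots,\eta_{2r}\in\mathcal N$ be orthogonal to a common primitive $\zeta_0\in\Lambda$. Suppose that some $\eta_i$ occurs only once in the list. We claim that
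\begin{equation}\label{corr}
\E_\ell\,E_{\eta_1}\cdots E_{\eta_r}\overline{E_{\eta_{r+1}}\cdots E_{\eta_{2r}}}\ll(\Delta J)^Cp^{-\kappa}.
\end{equation}
We may assume that $\Delta J$ is at most a small power of $p$. Two of the $\eta_i$ are distinct, so $J^{-4}\leq|\zeta_0|\leq\Delta^2R^2$. The product is invariant under scaling of $\ell$. So, with an error $O(\Delta^C/p)$, we may average over the affine plane $\ell(\zeta_0)=1$.

Choose $\xi_i\in\Lambda$ with $\xi_i\times\zeta_0=\eta_i$ and $|\xi_i|\leq(\Delta J)^C$. Write $\zeta=c\zeta_0+d\xi_i$. The condition $\ell(\zeta)=0$ becomes $c+d\,\ell(\xi_i)\equiv0$, and then $\ell(\zeta')\equiv-1/d$. Thus $E_{\eta_i}(\ell)$ is a function of the type in Lemma \ref{gowers}, with parameter $(\Delta J)^C$, evaluated at $\ell(\xi_i)$.

For $\eta_i\neq\eta_j$ we have $0<|\det(\zeta_0,\xi_i,\xi_j)|<p$. So the affine forms $\ell(\xi_i)$ and $\ell(\xi_j)$ have non-proportional linear parts. After collecting equal $\eta_i$, the claim follows from \eqref{vN} and Lemma \ref{gowers}.

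\textit{Step 3: moments.} Choose $\kappa_0$ so small that $J^{40}$ times the bound in \eqref{corr} is $O(\Delta^C)$. Since $|\mathcal N|\ll\Delta^3J^5$, the tuples covered by \eqref{corr} then contribute $O(\Delta^C)$ to each moment below.

Any two planes meet in a line, so the case $r=1$ gives
\begin{equation}\label{second}
\E_\ell|F_0|^2\ll\Delta^C\hgt\Lambda .
\end{equation}
Call $\mathcal S\subset\mathcal N$ a \emph{pencil} if its elements are orthogonal to a common non-zero vector. For a pencil, the case $r=4$ gives
$$\E_\ell\Big|\sum_{\eta\in\mathcal S}E_\eta\Big|^8\ll\Delta^C|\mathcal S|^4.$$

Let $\eta_0$ be a shortest non-zero vector of $\Lambda^*$, so that $|\eta_0|\ll1$. Sort the $\eta\neq\pm\eta_0$ by the direction of $\eta\times\eta_0$. This vector has length at most $\Delta R|\eta_0|$, and it lies in $\Lambda\cap\eta_0^\perp$, which has covolume $|\eta_0|$. So $\mathcal N$ is a disjoint union of $O(\Delta^2R^2)$ pencils. The inequalities of Minkowski and Cauchy--Schwarz give
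$$(\E_\ell|F_0|^8)^{1/4}\ll\Delta^CJ^{-1}R^2|\mathcal N|\ll\Delta^CJ^{2/3}\hgt\Lambda .$$

Let $F_0^\sharp$ be the restriction of $F_0$ to the set where $|F_0|>J^{12/25}$, and let $F_0^\flat=F_0-F_0^\sharp$. By \eqref{second} and the inequalities of H\"older and Chebyshev,
$$\E_\ell|F_0^\sharp|^2\ll\Delta^CJ^{2/3}\hgt\Lambda\cdot\big(J^{-24/25}\hgt\Lambda\big)^{3/4}\ll\Delta^CJ^{-1/20}(\hgt\Lambda)^{7/4}.$$
Integrate over $\Lambda$ and add \eqref{high}. We obtain
\begin{equation}\label{bottom}
\|F_0\|_2\ll\Delta^C,\qquad\|F_0^\sharp\|_2\ll\Delta^CJ^{-1/40},\qquad\|F_0^\flat\|_\infty\leq J^{12/25}.
\end{equation}

\textit{Step 4: the operator $\mathcal D$.} Counting cosets shows that $\mathcal D$ has norm $O(\Delta M)$ on $L^\infty$. Now let it act on the functions in $L^2(X)$ that are fixed by all $K_q$ with $q\neq p$ and by the principal congruence subgroup of level $p$. We use the spectral decomposition \cite{MW}.

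The non-generic constituents are characters and representations induced from characters of $GL_2\times GL_1$. Each has two Satake parameters at $2$ with ratio $2$, so $\mathcal R$ annihilates it. (The idea of removing part of the spectrum in this way is from \cite{LV}.)

Every other constituent $\sigma$ is an isobaric sum of unitary cuspidal representations, and has conductor at most $p^3$. On it, $\mathcal R$ is bounded. By Cauchy--Schwarz and Lemma \ref{li}, $\mathcal T$ acts by a scalar that is $O(T(pC(\sigma_\infty))^\epsilon)$. Convolution by $h$ has norm $O(\Delta/C(\sigma_\infty))$, as one sees by applying elements of the centre of the enveloping algebra to $h$. So $\mathcal D$ has norm $O(\Delta^2p^\epsilon)$ on this space.

Put $F^\flat=\mathcal DF_0^\flat$ and $F^\sharp=\mathcal DF_0^\sharp$. Since $MJ^{12/25}=p^{1/2}J^{-1/50}$, the required bounds follow from \eqref{bottom}.

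Finally, $F_0$ is a pseudo-Eisenstein series attached to $B$. So its generic constituents are unitary Borel Eisenstein series. On these $\mathcal T$ has norm at most $3$, which gives the first assertion.
\end{proof}

\subsection{The Theta Series}

Let $L$ and $Y$ be large parameters, and assume that $\Delta LY$ is at most a small power of $p$. For a prime $q\in[L,2L]$, say that $\gamma\in G(\Q_q)$ \emph{belongs to} $q$ if it lies in
$$K_q\diag(q,1,1)K_q\qquad\text{or}\qquad K_q\diag(q,1,q^{-1})K_q.$$
Write $\Theta^\gamma(g)=\Theta(g\gamma)$, and similarly for other functions.

\begin{lem}\label{gram}
There is a positive semidefinite kernel $\mathcal K(\gamma,\gamma')$ such that
$$\mathcal P\big(\Theta^\gamma\overline{\Theta^{\gamma'}}\big)(g)=\mathcal K(\gamma,\gamma')+O\big((\Delta LY)^Cp^{-\kappa}\big)\qquad\text{whenever }\hgt\Lambda(g)\leq Y.$$
We always have $\mathcal K(\gamma,\gamma')\ll\Delta^C$. If $\gamma$ and $\gamma'$ belong to different primes, then $\mathcal K(\gamma,\gamma')\ll\Delta^C/L$.
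\end{lem}

\begin{proof}
Let $\A^p$ denote the adeles away from $p$. Multiply $\gamma$ by a positive real scalar so that it lies in $G(\A)^1$. Let $\phi_\gamma$ be the Fourier transform on $(\A^p)^3$ of the right translate by $\gamma$ of $u\otimes\prod_{q\neq p}1_{\Z_q^3}$. With $c=p^2/(p^2+p+1)$, define
$$\mathcal K(\gamma,\gamma')=c\sum_{r\in\Z_{(p)}^\times}\bar\mu_3(r)\int_{(\A^p)^3}\phi_\gamma(y)\overline{\phi_{\gamma'}(ry)}\,dy .$$

The integral factors over the places. Normalise each factor by the $L^2$-norms of the two local functions. The product of all these norms is $\|u\|_2^2$, and the real factor is at most $1$ in absolute value. At a prime $q$ we have indicator functions of two lattices. If their relative elementary divisors are $q^{a_i}$, the factor is $q^{-\sum|a_i|/2}$. Its sum over the valuation of $r$ is
\begin{itemize}
\item $1+O(q^{-3/2})$ if neither $\gamma$ nor $\gamma'$ belongs to $q$;
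\item $O(q^{-1/2})$ if exactly one does;
\item $O(1)$ if both do.
\end{itemize}
This proves absolute convergence and the two bounds. The kernel is positive semidefinite, because a summable positive definite function on $\Z_{(p)}^\times$ has non-negative Fourier transform.

Apply Poisson summation to $\Theta^\gamma$, and replace the dual variable $\eta$ by $\eta/p$. This gives
$$\Theta^\gamma(g)=\frac{\tau}{p}\sum_{\eta\in\Z_{(p)}^3}\mu_3\big((\eta k_p^{-T})_3\big)\,\phi_\gamma\big(p^{-1/3}\eta g^{-T}\big),\qquad|\tau|=\sqrt p .$$
Here $p^{-1/3}$ acts only on the real coordinate, and $\mu_3$ is extended by zero to non-units. The average over $k_p$ of the term $(\eta,\eta')$ in $\Theta^\gamma\overline{\Theta^{\gamma'}}$ vanishes unless $\eta'\equiv r\eta\not\equiv0\pmod p$ for some $r$. In that case the characters average to $c\,\bar\mu_3(r)$.

The vectors that occur lie in $D^{-1}\Z^3$, for an integer $D\leq L^C$ prime to $p$. By the decay of $\hat u$ we may assume that $\eta g_\infty^{-T}$ and $\eta'g_\infty^{-T}$ have length at most $p^{2/5}$. Then $D^2(\eta\times\eta')g_\infty$ lies in $p\Lambda(g)$ and has length at most $D^2p^{4/5}<p/Y$. So it is zero, and $\eta'=r\eta$ with $r\in\Z_{(p)}^\times$. Up to a negligible error, the average is therefore
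$$c\sum_r\bar\mu_3(r)\,\frac1p\sum_{\eta\neq0}\phi_\gamma(p^{-1/3}\eta g^{-T})\,\overline{\phi_{\gamma'}(p^{-1/3}r\eta g^{-T})}.$$

Let $n$ be the height of the rational number $r$. One of $\eta$ and $r\eta$ lies in $nD^{-1}\Z^3$, so the term $r$ is $O((\Delta LY)^Cn^{-3})$. This disposes of $n>p^\kappa$, and the corresponding tail of $\mathcal K$ is $O((\Delta L)^Cp^{-\kappa/2})$. For $n\leq p^\kappa$ the inner sum is a Riemann sum for the integral in $\mathcal K$, with error $O((n\Delta LY)^Cp^{-1/3})$. Taking $\kappa$ small completes the proof.
\end{proof}

\section{Conclusion of the Proof}

\subsection{Amplification}

We now prove Theorem \ref{period}. Lemmas \ref{cusp} and \ref{flat} give
$$\mathcal I\ll\Delta^C\|\varphi\mathfrak h\|_2\|F\|_2\ll\Delta^Cp^\epsilon.$$
So we may assume that $\Delta$ is at most a small power of $p$.

For a prime $q\in[L,2L]$ consider the operators
$$T_q=q^{-1}[K_q\diag(q,1,1)K_q],\qquad T'_q=q^{-2}[K_q\diag(q,1,q^{-1})K_q].$$
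We have $T_qT_q^*=T_q'+1+q^{-1}+q^{-2}$. So one of $T_q$, $T_q'$ has an eigenvalue of modulus at least $1/2$ on $\varphi$. Choose such an operator for each $q$, and add them with suitable coefficients of modulus one. This gives an operator $\mathcal A\Psi=\sum_\gamma c_\gamma\Psi^\gamma$, with $O(L^5)$ terms, for which
\begin{equation}\label{amp}
\frac L{\log L}\,|\mathcal I|\ll\Big|\int_X\varphi\cdot\mathcal A(F\Theta)\Big| .
\end{equation}
Note that $\Theta^\gamma\ll(\Delta L)^C\mathfrak h$. We split the integral in \eqref{amp} according to the size of $\mathfrak h$.

\subsubsection*{Case I: $\mathfrak h>Y$}

By Lemmas \ref{cusp} and \ref{flat}, this region contributes
$$\ll(\Delta L)^C\|\varphi\,\mathfrak h\,1_{\mathfrak h>Y}\|_2\|F\|_2\ll(\Delta L)^Cp^\epsilon Y^{-1/2}.$$

\subsubsection*{Case II: $\mathfrak h\leq Y$}

By Cauchy--Schwarz and Lemma \ref{cusp}, this region contributes $O(\Delta^Cp^\epsilon S^{1/2})$, where
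$$S=\sum_{\gamma,\gamma'}c_\gamma\overline{c_{\gamma'}}\int_X\alpha_{\gamma,\gamma'}\beta_{\gamma,\gamma'},\qquad \alpha_{\gamma,\gamma'}=1_{\hgt\Lambda\leq Y}F^\gamma\overline{F^{\gamma'}},\qquad\beta_{\gamma,\gamma'}=1_{\hgt\Lambda'\leq Y}\Theta^\gamma\overline{\Theta^{\gamma'}}.$$
The function $\alpha_{\gamma,\gamma'}$ is $K''$-invariant. The function $\beta_{\gamma,\gamma'}$ is $K'$-invariant and is $O((\Delta LY)^C)$.

Split the first factor $F^\gamma$ according to $F=F^\flat+F^\sharp$. Apply Lemma \ref{inc} to the part with $F^\flat$, and bound the other part trivially. This gives
$$\int_X\alpha_{\gamma,\gamma'}(\beta_{\gamma,\gamma'}-\mathcal P\beta_{\gamma,\gamma'})\ll(\Delta LY)^C\big(p^{-1/2}\|F^\flat\|_\infty+\|F^\sharp\|_2\big)\|F\|_2\ll(\Delta LY)^Cp^{-\kappa}.$$
So we may replace $\beta_{\gamma,\gamma'}$ by $\mathcal P\beta_{\gamma,\gamma'}$. The total integrand then becomes
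$$1_{\hgt\Lambda(g)\leq Y}\int_{K_p}1_{\hgt\Lambda'(gk)\leq Y}\Big|\sum_\gamma c_\gamma F^\gamma(g)\Theta^\gamma(gk)\Big|^2dk .$$
Drop the inner cutoff by positivity, and apply Lemma \ref{gram}. Since $\mathcal K$ is positive semidefinite, we may then drop the outer cutoff as well. Hence
$$S\leq\sum_{\gamma,\gamma'}c_\gamma\overline{c_{\gamma'}}\,\mathcal K(\gamma,\gamma')\,\langle F^\gamma,F^{\gamma'}\rangle+O\big((\Delta LY)^Cp^{-\kappa}\big).$$

By Lemma \ref{flat}, $F$ is spherical and tempered at every prime of the amplifier. So
$$|\langle F^\gamma,F^{\gamma'}\rangle|\leq\Xi(\gamma'^{-1}\gamma)\|F\|_2^2,$$
where $\Xi$ is Harish-Chandra's spherical function. Fix primes $q,q'$, equal or not. The sum of $|c_\gamma c_{\gamma'}|\,\Xi(\gamma'^{-1}\gamma)$, over $\gamma$ belonging to $q$ and $\gamma'$ belonging to $q'$, is a product of two Satake transforms at the trivial parameter. So it is $O(1)$.

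There are $O(L)$ pairs with $q=q'$. There are $O(L^2)$ other pairs, and for these $\mathcal K\ll\Delta^C/L$. Therefore
$$S\ll\Delta^CL+(\Delta LY)^Cp^{-\kappa}.$$

Combining the two cases with \eqref{amp}, we find
$$\mathcal I\ll\Delta^Cp^\epsilon\big(L^{-1/2}+L^CY^{-1/2}+(LY)^Cp^{-\kappa}\big).$$
Take $Y=L^{2C+1}$, and let $L$ be a sufficiently small power of $p$. This proves Theorem \ref{period}.

\subsection{From the Period to the $L$-Values}

\begin{proof}[Proof of Theorem \ref{gl3}]
Fix the data of Lemma \ref{arch}(2). The exponent $A=A(\pi_\infty)$ may increase from line to line. For $x\in\R^3$ put $\rho=e^{(x_1+x_2+x_3)/3}$ and $a=\rho\diag(e^{-x_1},e^{-x_2},e^{-x_3})$. Replace
$$u(y)\ \text{ by }\ u(y/\rho),\qquad b(g)\ \text{ by }\ (a_1/a_3)\,b(a^{-1}g).$$
This multiplies $Z(\bs)$ by $e^{x\cdot\bs}$, and the new data have size $O(T^Ae^{C|x|})$.

Let $\mathbf c=(\frac34,\frac12,\frac14)$, and define
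$$\phi(x)=\int_{\Re\bs=\mathbf c}e^{x\cdot(\bs-\mathbf c)}\mathcal G(\bs)\,d\bs .$$
By \eqref{unfold} and Theorem \ref{period},
$$\phi(x)\ll T^Ae^{C|x|}p^{-\kappa}.$$
In the tube $|\Re\bs-\mathbf c|\leq1/10$ we have $|D(z)|\asymp1$, and $m(z)$ and $\Pi(z)$ are bounded. Move the contour to $\Re\bs=\mathbf c-x/(10|x|)$. Then \eqref{convex} and Lemma \ref{arch} give
$$\phi(x)\ll T^Ap^\epsilon e^{-|x|/10}.$$
Use the first bound when $|x|$ is below a small multiple of $\log p$, and the second bound otherwise. This shows $\|\phi\|_{L^1}\ll T^Ap^{-\kappa}$. By Fourier inversion, $\mathcal G(\bs)\ll T^Ap^{-\kappa}$ on $\Re\bs=\mathbf c$.

Put
$$m_0(z)=\E_{q\in\mathcal Q}(q/M)^{z_1},\qquad\mathcal G_0(\bs)=m_0(z)\Pi(z)Z(\bs)\mathcal L(\bs).$$
On $\Re\bs=\mathbf c$ we have $m=m_0+O(M^{-1/4})$. So $\mathcal G_0\ll T^Ap^{-\kappa}$ there too. The function
$$w\longmapsto\mathcal G_0\big(\tfrac12+it_1+w,\ \tfrac12+it_2,\ \tfrac12+it_3-w\big)$$
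is holomorphic and $O(T^Ap^\epsilon)$ for $|\Re w|\leq1/4$. It is $O(T^Ap^{-\kappa})$ on $\Re w=1/4$. By the three lines theorem it is $O(T^Ap^{-\kappa/2+\epsilon})$ at $w=0$.

At that point $|Z|\geq1$ by our choice of data, and $|m_0|\geq1/2$ by our choice of $\mathcal Q$. Also $|\Pi|\geq1$, since the Satake parameters have modulus one. Hence $\mathcal L\ll T^Ap^{-\kappa/2+\epsilon}$ at $w=0$, which is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\pi_f$ be the representation generated by $f$, with central character $\omega_f$. Its component at $p$ is $\Ind(\chi_1,\chi_2)$, where $\chi_1,\chi_2$ are unitary and $\chi_1$ is unramified. Since $\chi^2\neq1$, both $\chi_2$ and $\chi_2^2$ have conductor $p$.

A non-trivial self-twist of $\pi_f$ would be a quadratic character of conductor $p$. This would force $\chi_2^2$ to be unramified. So $\pi=\sym^2\pi_f$ is cuspidal \cite{GJ}.

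It satisfies the hypotheses of Theorem \ref{gl3} with
$$(\mu_1,\mu_2,\mu_3)=(\chi_2^2,\chi_1^2,\chi_1\chi_2),\qquad\vartheta=\omega_f^{-2},$$
and $\pi_\infty$ depends only on $k$. We have $\pi\otimes\vartheta=\tilde\pi$. For $(t_1,t_2,t_3)=(t,-t,t)$, the product in Theorem \ref{gl3} therefore has absolute value $|L(\frac12+it,\sym^2f)|^3$.
\end{proof}

\begin{proof}[Proof of the Corollary]
Smooth the sum at scale $N/U$, where $1\leq U\leq N$. By the bounds of Deligne and Deligne--Serre this costs $O(N^{1+\epsilon}/U)$. Theorem \ref{main} persists on $\Re s=\frac12+\epsilon$ by the Phragm\'en--Lindel\"of principle. So Mellin inversion bounds the smooth sum by $N^{1/2+\epsilon}p^{1/2-\delta}U^{A+1}$. For $N\geq p^{1-\delta}$ this is $O(N^{1-\delta/2+\epsilon}U^{A+1})$. Take $U$ to be a small power of $N$.
\end{proof}

\end{document}
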